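\documentclass[reqno,12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent{\textbf{#1}\ \ }}{\hfill$\Box$\bigskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{An analytic method for Tur\'an's hypergraph problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $t(k+1,r)$ be the least limiting edge density of $r$-uniform hypergraphs
with no $k+1$ independent vertices. In 1983 de Caen proved that
$t(k+1,r)\geq1/\binom{k}{r-1}$. We improve this bound by a factor that tends
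to infinity whenever $r$ and $k/r$ do. The factor is $(\ln m)^{1/2-o(1)}$,
where $m=\min\{r,k/r\}$. We obtain the corresponding bounds on the Lagrangian
and on the eigenvalues $\lambda^{(p)}$ of hypergraphs with given clique number.

The proof studies a convex variational problem on a random sample of the
vertices. It needs no assumption about codegrees or short cycles.
\end{abstract}

\tableofcontents
\bigskip

How dense can an $r$-uniform hypergraph be if it has no complete subgraph of
order $k+1$? Tur\'an \cite{Tur41} answered this question for $r=2$ and posed
it for larger $r$. For $r=2$ the answer has well-known analytic forms: the
theorem of Motzkin and Straus \cite{MoSt65} on Lagrangians and the bound of
Wilf \cite{Wil86} on the largest eigenvalue. Nikiforov \cite{Nik14}, building
on Keevash, Lenz and Mubayi \cite{KLM14}, showed that for every $r$ the
extremal problems for the size, the Lagrangian and the eigenvalues
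$\lambda^{(p)}$ of such hypergraphs are governed by one number, the Tur\'an
density. He also expressed the hope that analytic methods would lead to new
results on extremal problems for edges.

For $k\geq r\geq3$ not one of these densities is known; see the surveys
\cite{Kee11,Sid95}. In complementary form, the task is to find a large
independent set in a sparse hypergraph. Spencer \cite{Spe72} did so by taking
a random set of vertices and deleting one vertex from each edge inside it; see
also Caro and Tuza \cite{CaTu91}. De Caen \cite{deC83} obtained the standard
general bound, which for large $k$ exceeds Spencer's by a bounded factor.
There are improvements for small parameters and for $k=r$, such as
\cite{ChLu99,LuZh09,Raz10}, but we know of none by an unbounded factor. In fact,
de Caen's bound has the right order when $r$ is fixed, and Pikhurko
\cite{Pik25} proved that it has the right order when $k-r$ is fixed.
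\medskip

We show that it does not have the right order in general. The gain resembles
the logarithmic gain of Ajtai, Koml\'os, Pintz, Spencer and Szemer\'edi
\cite{AKPSS82} for hypergraphs without short cycles, which Duke, Lefmann and
R\"odl \cite{DLR95} extended to linear hypergraphs. Our point is that when $r$
is large, a gain of this kind is available in \emph{every} $r$-uniform
hypergraph of large average degree.
\medskip

The paper is organized as follows.

Section \ref{Def} states the results. They all come from Theorem \ref{thS},
which says that the edges in a random sample can be covered by unexpectedly
few vertices.

Section \ref{Var} introduces a variational problem that controls the
transversal number, and shows that its solution is stable under the deletion of
vertices.

Section \ref{Link} studies the edges through a random point of the sample when
only part of the sample is known.

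Section \ref{Main} proves Theorem \ref{thS}, and Section \ref{Apps} deduces the
other results.

Section \ref{Cons} raises some problems. Section \ref{basics} collects
notation and a standard identity for Poisson processes.

\section{\label{Def}The basic definitions and the main results}

An $r$\emph{-graph} is an $r$-uniform hypergraph. We write $|G|$ for the number
of edges of $G$, $\alpha(G)$ for its independence number and $\omega(G)$ for
its clique number. The \emph{transversal number} $\tau(G)$ is the least size of
a set of vertices that meets all edges.

\subsection{Tur\'an densities}

For $k\geq r\geq2$, let
\[
t(k+1,r):=\lim_{n\rightarrow\infty}\binom{n}{r}^{-1}\min\{|G|:G\text{ is an }
r\text{-graph of order }n\text{ and }\alpha(G)\leq k\}.
\]
The limit exists \cite{KNS64}, and the Tur\'an density of the complete
$r$-graph $K_{k+1}^{r}$ equals $1-t(k+1,r)$. De Caen's bound \cite{deC83} is
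\begin{equation}
t(k+1,r)\geq\binom{k}{r-1}^{-1}. \label{deC}
\end{equation}
Throughout the paper, for large $x$ we set
\[
\varphi(x):=\frac{\sqrt{\ln x}}{(\ln\ln x)^{5}}.
\]

\begin{theorem}
\label{thT}There are absolute constants $c>0$ and $m_{0}$ such that if
$m:=\min\{r,k/r\}\geq m_{0}$, then
\[
t(k+1,r)\geq c\,\varphi(m)\binom{k}{r-1}^{-1}.
\]
\end{theorem}

Thus, if $k\geq r^{1+\varepsilon}$ for a fixed $\varepsilon>0$, then
(\ref{deC}) can be multiplied by $(\ln r)^{1/2-o(1)}$. Here is a version for
individual hypergraphs. Spencer's bound is the same statement without the
factor $\varphi(r)$.

\begin{theorem}
\label{thI}There are absolute constants $c>0$ and $r_{0}$ such that if
$r\geq r_{0}$ and $G$ is an $r$-graph of order $n$ and average degree
$\bar{d}\geq r^{r}$, then
\[
\alpha(G)\geq n\left(c\,\varphi(r)/\bar{d}\right)^{1/(r-1)}.
\]
\end{theorem}

\subsection{$\lambda^{(p)}$ and the clique number}

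As in \cite{Nik14}, for an $r$-graph $G$ on $[n]$ and a real $p\geq1$ let
\[
P_{G}(\mathbf{x}):=r!\sum_{e\in E(G)}\prod_{i\in e}x_{i},\qquad
\lambda^{(p)}(G):=\max_{|\mathbf{x}|_{p}=1}P_{G}(\mathbf{x}).
\]
So $\lambda^{(1)}$ is the Lagrangian and $\lambda^{(r)}$ is the largest
eigenvalue. The following inequalities are hypergraph counterparts of those in
\cite{MoSt65,Wil86,Nik02}.

\begin{theorem}
\label{thL}Let $c,k,r,m$ be as in Theorem \ref{thT}, and put
$\pi_{0}:=1-c\,\varphi(m)/\binom{k}{r-1}$. If $G$ is an $r$-graph of order $n$
with $\omega(G)\leq k$, then for every $p\geq1$,
\[
\lambda^{(p)}(G)\leq\pi_{0}\,n^{r-r/p}\qquad\text{and}\qquad
\lambda^{(p)}(G)\leq\pi_{0}^{1/p}\left(r!|G|\right)^{1-1/p}.
\]
\end{theorem}

\subsection{Random samples}

Let $F$ be a hypergraph on $[n]$, not necessarily uniform. A \emph{point} is an
element of $[n]\times[0,1]$. Its first coordinate is its \emph{label} and its
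second coordinate is its \emph{time}. A set of points is an \emph{edge} if its
labels are distinct and form an edge of $F$. For a finite set $X$ of points,
$F[X]$ is the hypergraph of all edges contained in $X$; we identify it with its
edge set. Times do not affect which sets are edges. They serve only to reveal a
sample gradually.

Given $s>0$, let $\sigma$ be $s$ times the uniform probability measure on
$[n]\times[0,1]$. A \emph{sample of mean} $s$ is a Poisson process $\Pi$ with
intensity $\sigma$. It consists of a Poisson number, with mean $s$, of
independent uniform points. Its \emph{mean degree} is
\[
\deg(F,s):=\frac{1}{s}\,\E\sum_{e\in F[\Pi]}|e|
=\frac{1}{s}\sum_{f\in E(F)}|f|\left(\frac{s}{n}\right)^{|f|}.
\]

\begin{theorem}
\label{thS}There is an absolute constant $q_{0}$ with the following property.
Let $q\geq q_{0}$, and let $F$ be a hypergraph all of whose edges have at least
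$q$ vertices. If $\deg(F,s)\leq\varphi(q)$, then a sample $\Pi$ of mean $s$
satisfies
\[
\E\,\tau(F[\Pi])\leq450\,s/q.
\]
\end{theorem}

For comparison, write $\theta=\varphi(q)$. Taking one point from each edge gives
$\theta s/q$, and the usual random choice gives $(1+\ln\theta)s/q$; see
\cite{Alo90,Lov75}. For an arbitrary hypergraph with $s$ vertices, edges of size
$q$ and degree $\theta$, the logarithm is necessary. Indeed, the complements of
the linear hyperplanes in $\mathbb{F}_{2}^{j}$ have transversal number $j$,
while $\theta=2^{j-1}$ and $s/q\leq2$; replacing each vertex by several copies,
all lying in the same edges, makes $q$ as large as we wish. Theorem \ref{thS}
removes the logarithm for random samples, whatever $F$ may be.

\section{\label{Var}A variational problem for transversals}

Let $X$ be a finite set of points. For $\mathbf{x}\in[0,\infty)^{X}$ write
$x(e):=\sum_{w\in e}x_{w}$, and consider the function
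\[
\sum_{w\in X}x_{w}+\frac{1}{2}\sum_{e\in F[X]}\left(1-x(e)\right)_{+}^{2}.
\]
It is continuously differentiable and attains its minimum on $[0,\infty)^{X}$.
For a minimizer $\mathbf{x}$, define the \emph{weight} of an edge $e$ and the
\emph{load} of a point $w$ by
\[
y_{e}(X):=\left(1-x(e)\right)_{+},\qquad\ell_{w}(X):=\sum_{e\ni w}y_{e}(X).
\]
The partial derivative in $x_{w}$ is $1-\ell_{w}(X)$. Hence
\begin{equation}
\ell_{w}(X)\leq1\text{ for all }w\in X,\text{ with equality if }x_{w}>0.
\label{KKT}
\end{equation}

Quadratic regularization is a familiar way to make an optimum stable; see,
e.g., \cite{BoEl02}. We need the following form of this principle. Its proof,
applied with $B=\varnothing$, also shows that the weights do not depend on the
choice of the minimizer.

\begin{lemma}
\label{leSt}If $B\subset X$, then
\[
\sum_{e\in F[X\setminus B]}\left(y_{e}(X)-y_{e}(X\setminus B)\right)^{2}\leq|B|.
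\]
\end{lemma}

\begin{proof}
Use the letters $x,y,\ell$ for $X$, and $x',y',\ell'$ for $X'=X\setminus B$.
For $w\in X'$, let $m_{w}$ be the sum of $y_{e}$ over the edges that contain $w$
and meet $B$. The function $z\mapsto(1-z)_{+}$ is nonincreasing and
$1$-Lipschitz, so
\begin{align*}
\sum_{e\in F[X']}(y_{e}-y_{e}')^{2}
&\leq\sum_{e\in F[X']}(y_{e}-y_{e}')\left(x'(e)-x(e)\right)\\
&=\sum_{w\in X'}(x_{w}'-x_{w})(\ell_{w}-m_{w}-\ell_{w}').
\end{align*}
By (\ref{KKT}), $x_{w}'(\ell_{w}-\ell_{w}')\leq0$ and
$x_{w}(\ell_{w}'-\ell_{w})\leq0$. Therefore the last sum is at most
\[
\sum_{w\in X'}x_{w}m_{w}\leq\sum_{e\cap B\neq\varnothing}y_{e}\,x(e)
\leq\sum_{e\cap B\neq\varnothing}y_{e}\leq\sum_{w\in B}\ell_{w}\leq|B|.
\]
Here we used that $x(e)<1$ whenever $y_{e}>0$.
\end{proof}

\begin{lemma}
\label{leRo}If $\theta\geq1$ and $Y:=\sum_{e\in F[X]}y_{e}(X)$, then
\[
\tau(F[X])\leq(2\ln\theta+2)Y+|F[X]|/\theta.
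\]
\end{lemma}

\begin{proof}
By (\ref{KKT}), $\sum_{w}x_{w}=\sum_{w}x_{w}\ell_{w}=\sum_{e}y_{e}x(e)\leq Y$.
Select each point $w$ independently with probability
$\min\{1,2x_{w}\ln\theta\}$. An edge with $x(e)\geq1/2$ is missed with
probability at most $1/\theta$. The other edges have $y_{e}>1/2$, so there are
at most $2Y$ of them. Add one point from each missed edge and take expectations.
\end{proof}

So it is enough to show that the average load in a sample is small. The idea is
as follows. Suppose that a point often lies in an edge of weight at least
$1/d$. By independence, it should sometimes lie in $2d$ such edges. If these
edges hardly affect each other's weights, the load exceeds $1$, contrary to
(\ref{KKT}). The difficulty is that the edges of an arbitrary hypergraph may
overlap in any way. The next section deals with this.

\section{\label{Link}The link of a random point}

In this section $F$ is a hypergraph, $\Pi$ is a sample of mean $s$, and
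$\deg(F,s)\leq\theta$. Let $u$ be a point with time $1$ and a uniform random
label, independent of $\Pi$. Write $A+u$ for $A\cup\{u\}$, and put
\[
X:=\Pi+u,\qquad\cL:=\{A\subset\Pi:A+u\text{ is an edge}\}.
\]
Edges and weights do not depend on times. Thus Mecke's formula (\ref{Mecke})
gives
\begin{equation}
\E|\cL|=\deg(F,s)\leq\theta,\qquad
\E\sum_{w\in\Pi}\ell_{w}(\Pi)=s\,\E\,\ell_{u}(X). \label{root}
\end{equation}

\subsection{Planting edges}

Let $0<a<1$. For a set $A$ of points, let $A^{\leq a}$ be the set of its points
with time at most $a$. Put $J_{a}:=\Pi\setminus\Pi^{\leq a}$, and let $\cF_{a}$
be the $\sigma$-algebra generated by $u$ and $J_{a}$. Thus $\cF_{b}\subset\cF_{a}$
if $a<b$.

Given $\cF_{a}$, the possible members of $\cL$ are described by a finite measure
$\nu_{a}$ on finite sets of points, defined by
\[
\int f\,d\nu_{a}:=\sum_{B\subset J_{a}}\sum_{j\geq0}\frac{1}{j!}
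\int_{([n]\times[0,a])^{j}}f(A)\,\mathbf{1}[A+u\text{ is an edge}]\,
d\sigma^{j}(w_{1},\ldots,w_{j}),
\]
where $A=B\cup\{w_{1},\ldots,w_{j}\}$.

\begin{lemma}
\label{lePl}For every $h\geq1$ and every nonnegative measurable function $f$,
which may also depend on $u$,
\[
\E\Big[\sum f(A_{1},\ldots,A_{h},\Pi)\,\Big|\,\cF_{a}\Big]
=\E\Big[\int f(A_{1},\ldots,A_{h},\Pi\cup A_{1}\cup\cdots\cup A_{h})\,
d\nu_{a}^{h}\,\Big|\,\cF_{a}\Big].
\]
The sum is over all $(A_{1},\ldots,A_{h})\in\cL^{h}$ for which
$A_{1}^{\leq a},\ldots,A_{h}^{\leq a}$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Fix the sets $A_{i}\cap J_{a}$ and the numbers $j_{i}=|A_{i}^{\leq a}|$. Each
choice of disjoint sets $A_{i}^{\leq a}$ corresponds to $j_{1}!\cdots j_{h}!$
sequences of $j_{1}+\cdots+j_{h}$ distinct points of $\Pi^{\leq a}$. This
Poisson process is independent of $\cF_{a}$. Apply (\ref{Mecke}) to it and sum
over the fixed data.
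\end{proof}

In particular, the total mass of $\nu_{a}$ is
\[
Z_{a}:=\E\left[\,|\cL|\mid\cF_{a}\right].
\]
We have $\E Z_{a}\leq\theta$, and $\E[Z_{a}\mid\cF_{b}]=Z_{b}$ if $a<b$.

\subsection{Close pairs}

Fix $0<a<b<1$. Call two sets of points \emph{close} if they have a common point
with time in $(a,b]$. Let $I_{a,b}$ be the $\nu_{a}^{2}$-measure of the set of
close pairs. We show that close pairs force $Z_{a}$ to fluctuate around $Z_{b}$.
This will let us choose $a$ and $b$ by an energy increment argument of the usual
kind. For $D>0$ put
\[
g(z):=\min\{z,D\},\qquad\psi(z):=\int_{0}^{z}g(v)\,dv.
\]
The function $\psi$ is convex and $0\leq\psi(z)\leq Dz$ for $z\geq0$.

\begin{lemma}
\label{leCl}We have
\[
\E\left[I_{a,b}\,;\ Z_{a}\leq D,\ Z_{b}\leq D\right]
\leq2\left(\E\,\psi(Z_{a})-\E\,\psi(Z_{b})\right).
\]
\end{lemma}

\begin{proof}
For a set $A$, let $A^{\circ}$ be the set of its points with time in $(a,b]$,
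and let
\[
Z_{a}(A):=\nu_{a}\{A':A'\cap A^{\circ}=\varnothing\}.
\]
This is the value that $Z_{a}$ takes when $J_{a}$ is replaced by
$J_{a}\setminus A^{\circ}$. We have $I_{a,b}=\int(Z_{a}-Z_{a}(A))\,d\nu_{a}(A)$.
Hence the nonnegative variable
\[
I':=\int\left(g(Z_{a})-g(Z_{a}(A))\right)d\nu_{a}(A)
\]
equals $I_{a,b}$ whenever $Z_{a}\leq D$. Apply Lemma \ref{lePl} with $h=1$,
first at $a$ and then at $b$. This gives
\[
\E\Big[\int g(Z_{a}(A))\,d\nu_{a}(A)\,\Big|\,\cF_{b}\Big]
=\E\Big[\sum_{A\in\cL}g(Z_{a}(A))\,\Big|\,\cF_{b}\Big]
=Z_{b}\,\E\left[g(Z_{a})\mid\cF_{b}\right].
\]
In the second step, the points added to $J_{a}$ are exactly those of
$A^{\circ}$, and the definition of $Z_{a}(A)$ removes them again. Since
$\E[Z_{a}\mid\cF_{b}]=Z_{b}$, it follows that
\[
\E[I'\mid\cF_{b}]=\E\left[(Z_{a}-Z_{b})g(Z_{a})\mid\cF_{b}\right]
=\E\left[(Z_{a}-Z_{b})(g(Z_{a})-g(Z_{b}))\mid\cF_{b}\right].
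\]
If $z\geq0$ and $0\leq z'\leq D$, then
\[
\tfrac{1}{2}(z-z')(g(z)-g(z'))\leq\int_{z'}^{z}(g(v)-g(z'))\,dv
=\psi(z)-\psi(z')-g(z')(z-z').
\]
Indeed, equality holds for $z\leq z'$, and for $z>z'$ the inequality follows
from the concavity of $g$. The right side is nonnegative for all $z,z'\geq0$.
Substituting $z=Z_{a}$ and $z'=Z_{b}$, we get
$\E[I';\,Z_{b}\leq D]\leq2(\E\,\psi(Z_{a})-\E\,\psi(Z_{b}))$, as required.
\end{proof}

\subsection{Pairs that are not close}

Edges that are not close seldom affect each other's weights.

\begin{lemma}
\label{leIn}Let $0<2a\leq b\leq1/2$ and $\gamma>0$. Let $M$ be the number of
pairs $(A,A')\in\cL^{2}$ such that $A\cap A'$ has no point with time at most
$b$, and
\[
y_{A'+u}(X\setminus A^{\leq a})\geq y_{A'+u}(X)+\gamma.
\]
Then $\E M\leq2a\theta/(b\gamma^{2})$.
\end{lemma}

\begin{proof}
For $e,e'\in F[\Pi]$, write $e\rightarrow e'$ if $e'\cap e^{\leq a}=\varnothing$
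and $y_{e'}(\Pi\setminus e^{\leq a})\geq y_{e'}(\Pi)+\gamma$. By Lemma
\ref{leSt}, for each $e$ there are at most $|e^{\leq a}|/\gamma^{2}$ edges $e'$
with $e\rightarrow e'$. Let the role of $u$ be played in turn by each point of
$\Pi$ with time in $(b,1]$. By (\ref{Mecke}),
\[
(1-b)s\,\E M=\E\sum_{e\rightarrow e'}|e\cap e'|\cdot
\mathbf{1}[\text{all times in }e\cap e'\text{ exceed }b].
\]
Condition on the number of points of $\Pi$, on their labels, and on which of
them have time at most $a$. This determines $F[\Pi]$ and the relation
$\rightarrow$. The remaining times are independent and uniform in $(a,1]$. So a
pair with $|e\cap e'|=j$ contributes in expectation
\[
j\left(\frac{1-b}{1-a}\right)^{j}\leq j\exp(-jb/2)\leq\frac{1}{b}.
\]
Finally, $\E\sum_{e}|e^{\leq a}|\leq a\theta s$. Hence
$(1-b)s\,\E M\leq a\theta s/(b\gamma^{2})$.
\end{proof}

\section{\label{Main}Transversals of random samples}

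Let $F$, $q$ and $s$ be as in Theorem \ref{thS}, and keep the notation of
Section \ref{Link}. Put
\[
\theta:=\varphi(q),\qquad\eta:=1/\ln^{2}\theta,\qquad D:=\theta/\eta.
\]
We assume throughout that $q$, and hence $\theta$, is sufficiently large. Let
$N_{d}$ be the number of edges $e\in F[X]$ with $u\in e$ and $y_{e}(X)\geq1/d$.
By (\ref{KKT}), $N_{d}\leq d$. The main step is to show that on average $N_{d}$
is much smaller.

\begin{proposition}
\label{proN}If $d$ is an integer and $1\leq d\leq2\theta\ln\theta$, then
$\E N_{d}\leq37\eta d$.
\end{proposition}

\begin{proof}
Set
\[
h:=2d,\qquad\gamma:=h^{-2},\qquad R:=\theta^{16h},\qquad
T:=\left\lceil\theta^{2}/(\eta^{4}d)\right\rceil.
\]

\emph{Step 1: choosing $a$ and $b$.} Let $a_{i}:=R^{\,i-T-1}$ for
$i=0,\ldots,T$. We have $T+1\leq3\theta^{2}/(\eta^{4}d)$ and
$\ln\theta\leq\frac{1}{2}\ln\ln q$. Hence
\[
(T+1)\ln R\leq96\,\theta^{2}\ln^{9}\theta\leq\tfrac{1}{2}\ln q,
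\]
and so $q^{-1/2}\leq a_{0}<\cdots<a_{T}=1/R$. The $T$ differences
$\E\,\psi(Z_{a_{i}})-\E\,\psi(Z_{a_{i+1}})$ add up to at most
$\E\,\psi(Z_{a_{0}})\leq D\theta$. Choose $a=a_{i}$ and $b=a_{i+1}=Ra$ for which
the difference is at most $D\theta/T$. Write $\nu:=\nu_{a}$, and define the event
\[
\mathcal{G}:=\left\{Z_{a}\leq D,\ Z_{b}\leq D,\ I_{a,b}\leq\eta^{2}d/16\right\}
\in\cF_{a}.
\]
By Markov's inequality and Lemma \ref{leCl},
\begin{equation}
1-\PP(\mathcal{G})\leq2\eta+\frac{2D\theta}{T}\cdot\frac{16}{\eta^{2}d}
\leq34\eta. \label{bad}
\end{equation}

\emph{Step 2: reduction to a rare event.} Let $\mathcal{H}$ be the family of all
finite sets $A$ of points such that $A+u$ is an edge,
\[
A^{\leq a}\neq\varnothing,\qquad\text{and}\qquad y_{A+u}(X\cup A)\geq1/d.
\]
Put $L:=\nu(\mathcal{H})\leq Z_{a}$, and let
$\mathcal{B}:=\mathcal{G}\cap\{L\geq\eta d\}$.

The expected number of $A\in\cL$ with $A^{\leq a}=\varnothing$ is at most
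$\theta(1-a)^{q-1}\leq\eta$, because $a\geq q^{-1/2}$. By Lemma \ref{lePl}, the
number of the other edges counted by $N_{d}$ has the same conditional
expectation as $L$, given $\cF_{a}$. Using $N_{d}\leq d$ and (\ref{bad}), we get
\[
\E N_{d}\leq34\eta d+\eta+\E[L;\mathcal{G}]
\leq35\eta d+\eta+D\,\PP(\mathcal{B}).
\]
It remains to prove that
\begin{equation}
D\,\PP(\mathcal{B})\leq\eta. \label{goal}
\end{equation}

\emph{Step 3: many tuples without close pairs.} Let $\cT$ be the set of all
$(A_{1},\ldots,A_{h})\in\mathcal{H}^{h}$ such that $A_{i}$ and $A_{j}$ are not
close for $i\neq j$. Suppose that $\mathcal{B}$ holds. Then
$I_{a,b}\leq L^{2}/(8h)$. Discard each $A\in\mathcal{H}$ for which the sets close
to $A$ have $\nu$-measure greater than $L/(4h)$. The discarded sets have measure
at most $L/2$. Choose $A_{1},\ldots,A_{h}$ in turn from the remaining sets,
avoiding those close to an earlier choice. At each step the available measure is
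at least $L/4$. Therefore
\begin{equation}
\nu^{h}(\cT)\geq(L/4)^{h}\geq(\eta/4)^{h}\qquad\text{on }\mathcal{B}.
\label{low}
\end{equation}

\emph{Step 4: in each such tuple one edge affects another.} For
$(A_{1},\ldots,A_{h})\in\cT$ and $S\subset[h]$, put $e_{i}:=A_{i}+u$ and
$X_{S}:=X\cup\bigcup_{i\in S}A_{i}$. For $\nu^{h}$-almost every tuple in $\cT$
the nonempty sets $A_{i}^{\leq a}$ are pairwise disjoint, and so the edges
$e_{i}$ are distinct. Call a nonempty set $S$ \emph{sound} if
\[
y_{e_{i}}(X_{S})\geq1/d-(|S|-1)\gamma\qquad\text{for all }i\in S.
\]
The right side always exceeds $1/h$. Singletons are sound by the definition of
$\mathcal{H}$. The set $[h]$ is not sound, since otherwise
$\ell_{u}(X_{[h]})>1$.

Take a minimal nonempty set $S$ that is not sound, and let $j=|S|\geq2$.
Renumber so that $S=[j]$ and the inequality fails for $i=1$. Since $[j-1]$ is
sound, the following hold:
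\begin{enumerate}
\item[(i)] $y_{e_{i}}(X_{[j-1]})>1/h$ for $i=1,\ldots,j-1$;
\item[(ii)] $y_{e_{1}}(X_{[j-1]})\geq y_{e_{1}}(X_{[j]})+\gamma$;
\item[(iii)] $A_{1}$ and $A_{j}$ are not close.
\end{enumerate}
Let $\cT_{j}$ be the set of all $j$-tuples with these three properties. There
are at most $h^{j}$ ways to choose and number $S$, and $\nu$ has mass at most $D$
on $\mathcal{G}$. Hence
\begin{equation}
\nu^{h}(\cT)\leq\sum_{j=2}^{h}h^{j}D^{h-j}\,\nu^{j}(\cT_{j})
\qquad\text{on }\mathcal{G}. \label{up}
\end{equation}

\emph{Step 5: counting.} By Lemma \ref{lePl}, $\E\,\nu^{j}(\cT_{j})$ is the
expected number of tuples $(A_{1},\ldots,A_{j})\in\cL^{j}$, with the sets
$A_{i}^{\leq a}$ pairwise disjoint, that satisfy (i)--(iii) after the
replacements
\[
X_{[j]}=X,\qquad X_{[j-1]}=X\setminus A_{j}^{\leq a}.
\]
For such a tuple, the pair $(A_{j},A_{1})$ is counted by $M$ in Lemma
\ref{leIn}. Once $A_{j}$ is chosen, (i) and (\ref{KKT}), applied to
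$X\setminus A_{j}^{\leq a}$, leave at most $h$ choices for each of
$A_{2},\ldots,A_{j-1}$. Thus
\[
\E\,\nu^{j}(\cT_{j})\leq h^{j-2}\,\E M\leq h^{j-2}\cdot2\theta h^{4}/R.
\]
Together with (\ref{low}) and (\ref{up}), this gives
\[
(\eta/4)^{h}\,\PP(\mathcal{B})\leq h^{2h+5}D^{h}\cdot2\theta/R.
\]
Each of the numbers $h$, $D$, $4/\eta$ and $2\theta$ is at most $\theta^{2}$, and
$h\geq2$. Therefore
\[
D\,\PP(\mathcal{B})\leq\theta^{8h+14}/\theta^{16h}\leq\theta^{-2}\leq\eta.
\]
This proves (\ref{goal}) and the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thS}]
Let $d_{0}$ be the power of $2$ with $\theta\ln\theta\leq d_{0}<2\theta\ln\theta$.
Every weight is either less than $1/d_{0}$ or lies in $[1/d,2/d)$ for some
$d\in\{1,2,4,\ldots,d_{0}\}$. There are at most $2\ln\theta$ such values of $d$.
By (\ref{root}) and Proposition \ref{proN},
\[
\E\,\ell_{u}(X)\leq\frac{\theta}{d_{0}}+\sum_{d}\frac{2}{d}\,\E N_{d}
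\leq\frac{1}{\ln\theta}+2\ln\theta\cdot74\eta=\frac{149}{\ln\theta}.
\]
All edges have at least $q$ points. So $\E|F[\Pi]|\leq\theta s/q$ and, by
(\ref{root}),
\[
\E\sum_{e\in F[\Pi]}y_{e}(\Pi)\leq\frac{1}{q}\,\E\sum_{w\in\Pi}\ell_{w}(\Pi)
\leq\frac{149\,s}{q\ln\theta}.
\]
Since $2\ln\theta+2\leq3\ln\theta$, Lemma \ref{leRo} gives
$\E\,\tau(F[\Pi])\leq447s/q+s/q$.
\end{proof}

\section{\label{Apps}Independent sets, Tur\'an densities and $\lambda^{(p)}$}

\begin{proof}[Proof of Theorem \ref{thI}]
Let $s:=n(\varphi(r)/\bar{d})^{1/(r-1)}$. Then $s\leq n/r$ and
$\deg(G,s)=\bar{d}(s/n)^{r-1}=\varphi(r)$. From a sample $\Pi$ of mean $s$,
delete a smallest transversal of $G[\Pi]$ and one point from each pair with
equal labels. The remaining labels are distinct and form an independent set. By
Theorem \ref{thS} with $q=r$,
\[
\alpha(G)\geq s-\frac{450s}{r}-\frac{s^{2}}{2n}\geq s\left(1-\frac{451}{r}\right).
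\]
The assertion follows because $(1-451/r)^{r-1}$ has a positive limit.
\end{proof}

This argument already gives Theorem \ref{thT} when $k\geq r^{2}$. For smaller $k$
the fluctuation of $|\Pi|$ is too costly. So we first fix most of the
independent set, and use a Poisson sample only for the rest.
\bigskip

\begin{proof}[Proof of Theorem \ref{thT}]
Let $m$ be large, and put
\[
K:=1802,\quad q:=\lfloor\sqrt{m}\rfloor,\quad\theta:=\varphi(q),\quad
s:=4qk/r,\quad s_{0}:=\lceil k-s+Kk/r\rceil.
\]
Let $G$ be an $r$-graph on $[n]$, where $n$ is large in terms of $k$, and let
$\varrho:=r!|G|/n^{r}$. We shall show that if
\begin{equation}
\varrho\binom{k}{r-1}\leq\frac{\theta}{8}\exp(-K-22), \label{sparse}
\end{equation}
then $\alpha(G)>k$. Since $\varphi(q)\geq\varphi(m)/2$, this proves the theorem.

Let $\beta:=rs/(s_{0}-r)$. We have $s_{0}\leq k$, $q^{2}\leq r$ and
$q^{2}\leq k/r$. Hence $s_{0}-r\geq k(1-5/q)$, and so
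\[
4q\leq\beta\leq4q+21\leq5q.
\]
Also,
\[
\binom{s_{0}}{r}\leq\binom{k}{r}\exp\left(-\frac{r(k-s_{0})}{k}\right)
\leq\frac{k}{r}\binom{k}{r-1}\exp(-4q+K+1).
\]
With (\ref{sparse}), this gives
\begin{equation}
\varrho\binom{s_{0}}{r}\exp(\beta)\leq\frac{\theta k}{8r}. \label{count}
\end{equation}

Let $v_{1},\ldots,v_{s_{0}}$ be independent uniform vertices of $G$, and let
$\Pi$ be an independent sample of mean $s$. A \emph{$j$-pair} is a pair $(U,B)$,
where $U\subset[s_{0}]$, $|U|=r-j$, $B\subset\Pi$ and $|B|=j$, such that the
vertices $v_{i}$, $i\in U$, and the labels of $B$ are $r$ distinct vertices
forming an edge of $G$. Let $\mu_{j}$ be the expected number of $j$-pairs given
$v_{1},\ldots,v_{s_{0}}$. By (\ref{count}),
\[
\E\mu_{j}=\varrho\binom{s_{0}}{r-j}\frac{s^{j}}{j!}
\leq\varrho\binom{s_{0}}{r}\frac{\beta^{j}}{j!}
\leq\frac{\theta k}{8r}\cdot\exp(-\beta)\frac{\beta^{j}}{j!}.
\]
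By Chernoff's bound, a Poisson variable with mean $\beta\geq4q$ is less than $q$
with probability at most $\exp(-q)\leq1/\theta$. Therefore
\[
\E\sum_{j}j\mu_{j}\leq\frac{\beta\theta k}{8r}\leq\frac{5}{32}\theta s,\qquad
\E\sum_{j<q}\mu_{j}\leq\frac{k}{8r}.
\]
By Markov's inequality, and since $n$ is large, we can fix distinct vertices
$v_{1},\ldots,v_{s_{0}}$ such that
\[
\sum_{j}j\mu_{j}\leq\theta s\qquad\text{and}\qquad\sum_{j<q}\mu_{j}\leq k/r.
\]

Let $F$ consist of all sets of at least $q$ vertices that can be extended to an
edge of $G$ by adding some, possibly none, of the vertices $v_{i}$. Every edge of
$F[\Pi]$ with $j$ points belongs to a $j$-pair, so $\deg(F,s)\leq\theta$. By
Theorem \ref{thS}, $\E\,\tau(F[\Pi])\leq450s/q=1800k/r$.

Start with $v_{1},\ldots,v_{s_{0}}$ and the points of $\Pi$. Delete a smallest
transversal of $F[\Pi]$, one member of each $j$-pair with $j<q$, and one member
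of each pair that represents the same vertex twice. What remains is an
independent set of $G$. As $n\rightarrow\infty$, its expected size is at least
\[
s_{0}+s-\frac{1800k}{r}-\frac{k}{r}-o(1)\geq k+\frac{k}{r}-o(1)>k,
\]
completing the proof.
\end{proof}

Theorem \ref{thL} now follows from the results on flat properties in
\cite{Nik14}. We include the short argument.
\bigskip

\begin{proof}[Proof of Theorem \ref{thL}]
Any two vertices of $K_{k+1}^{r}$ lie in a common edge, so no blow-up of $G$
contains $K_{k+1}^{r}$. If $\mathbf{x}\geq0$ and $|\mathbf{x}|_{1}=1$, then
$P_{G}(\mathbf{x})$ is the limiting edge density of blow-ups of $G$ with class
sizes asymptotically proportional to $\mathbf{x}$. Hence, by Theorem \ref{thT},
\[
P_{G}(\mathbf{x})\leq\left(1-t(k+1,r)\right)|\mathbf{x}|_{1}^{r}
\leq\pi_{0}|\mathbf{x}|_{1}^{r}\qquad\text{for all }\mathbf{x}\geq0.
\]
Now choose $\mathbf{x}\geq0$ with $|\mathbf{x}|_{p}=1$ and
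$P_{G}(\mathbf{x})=\lambda^{(p)}(G)$. The first bound follows from
$|\mathbf{x}|_{1}\leq n^{1-1/p}$. The second follows from H\"older's inequality:
\[
P_{G}(\mathbf{x})\leq(r!|G|)^{1-1/p}P_{G}(x_{1}^{p},\ldots,x_{n}^{p})^{1/p}
\leq(r!|G|)^{1-1/p}\pi_{0}^{1/p}.
\]
\end{proof}

\section{\label{Cons}Concluding remarks}

Theorem \ref{thT} shows that the product $t(k+1,r)\binom{k}{r-1}$ is unbounded,
but it does not determine its order. The upper bounds from the constructions in
\cite{FrRo85,Sid97} are much larger than our lower bound. Also, our constants
are such that nothing new follows for small $r$.

The square root in $\varphi$ comes from Step 1 in the proof of Proposition
\ref{proN}. Up to logarithmic factors, we need $\theta^{2}/d$ scales, and
consecutive scales differ by a factor exponential in $d$. All of them must fit
between $1/q$ and $1$. A more economical treatment of close pairs might settle
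the following question.

\begin{question}
Does Theorem \ref{thS} hold with $c\ln q$ in place of $\varphi(q)$, and with
another absolute constant in place of $450$?
\end{question}

A polynomial gain would probably require a different method.

\begin{problem}
Decide whether there is an $\varepsilon>0$ such that
$t(k+1,r)\geq r^{\varepsilon}/\binom{k}{r-1}$ for all large $r$ and all
$k\geq r^{2}$.
\end{problem}

Finally, the product $t(k+1,r)\binom{k}{r-1}$ is bounded if $r$ is bounded, as
disjoint unions of cliques show. It is also bounded if $k-r$ is bounded, by
\cite{Pik25}. Theorem \ref{thT} leaves one range undecided.

\begin{question}
Does $t(k+1,r)\binom{k}{r-1}$ tend to infinity when $k-r\rightarrow\infty$ and
$k=O(r)$?
\end{question}

\section{\label{basics}Notation and some basic facts}

We write $[n]=\{1,\ldots,n\}$ and $z_{+}=\max\{z,0\}$. The $l^{p}$ norm of a
vector $\mathbf{x}$ is $|\mathbf{x}|_{p}$. For a random variable $W$ and an event
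$\mathcal{A}$, $\E[W;\mathcal{A}]$ stands for $\E[W\mathbf{1}_{\mathcal{A}}]$.
The $j$-fold product of a measure $\nu$ is $\nu^{j}$.

A set of vertices is \emph{independent} if it contains no edge. A
\emph{blow-up} of an $r$-graph is obtained by replacing each vertex with a class
of vertices, and each edge with all $r$-sets that take one vertex from each of
its classes.
\medskip

We use \emph{Mecke's formula} in its multivariate form; see
\cite[Chapter 4]{LaPe18}. \emph{Let $\Pi$ be a Poisson process with finite
nonatomic intensity $\sigma$. For every $j\geq1$ and every nonnegative
measurable function $f$,}
\begin{equation}
\E\sum f(w_{1},\ldots,w_{j},\Pi)
=\int\E f\left(w_{1},\ldots,w_{j},\Pi\cup\{w_{1},\ldots,w_{j}\}\right)d\sigma^{j},
\label{Mecke}
\end{equation}
\emph{where the sum is over all sequences of $j$ distinct points of $\Pi$.}

\renewcommand{\refname}{List of references}
\end{document}
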